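\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Triply Periodic Minimal Surfaces with\\ Prescribed Symmetry Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\sc Abstract.}
We prove that each of the 230 space groups is the full symmetry group of infinitely many embedded triply periodic minimal surfaces. The surfaces are obtained by doubling a classical example four times. Their period problem is solved by maximizing area, and unwanted symmetries are destroyed by trapping some of the necks.

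\section{Introduction}

In this paper, a {\em triply periodic minimal surface} is a connected, non-planar, properly embedded minimal surface $\Sigma\subset\R^3$ that is preserved by a lattice of translations. The group $\Sym(\Sigma)$ of all Euclidean isometries preserving $\Sigma$ is crystallographic. Its type is therefore one of the 230 space groups.

Most known examples were found by starting from a group. This is how the surfaces of Schwarz (\cite{schw}), Schoen (\cite{sch}) and Karcher (\cite{ka}) arise, and Fischer and Koch searched the space groups systematically for more (\cite{fk}). Fujimori and Weber (\cite{fw}) treated the groups generated by vertical and horizontal mirrors in a uniform way. The group is always chosen large, so that the period problem stays small. The families of Meeks (\cite{me}) and Traizet (\cite{tr}) contain surfaces with little symmetry, but they rely on deforming the lattice or on a distinguished direction. A cubic group permits neither.

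To our knowledge, it has remained open which space groups occur. It is easy to find a surface that is invariant under a given group. The difficulty is that such a surface tends to have more symmetries than were asked for.

\begin{theorem}\label{thm:main}
Each of the $230$ space groups is the full symmetry group of infinitely many pairwise non-similar, embedded, triply periodic minimal surfaces.
\end{theorem}

This is a consequence of a general symmetry breaking theorem.

\begin{theorem}\label{thm:break}
Let $\Sigma_0$ be a triply periodic minimal surface and $G\subset\Sym(\Sigma_0)$ a crystallographic subgroup. Assume that every $G$-invariant normal Jacobi vector field on $\Sigma_0$ is the normal part of a translation. Then there are triply periodic minimal surfaces $M$ with $\Sym(M)=G$ whose genus per translational unit is arbitrarily large.
\end{theorem}

The genus is enormous. Also, Theorem \ref{thm:main} realizes each type of group with one convenient choice of lattice parameters, not with all of them.

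We will construct $M$ by {\em doubling}: a surface is replaced by two nearby copies, joined by many small catenoidal necks. This method is due to Kapouleas (\cite{ky,km}). Chu and Stern (\cite{cs}) had the idea of placing the necks at an extremum of a Coulomb type energy, and doubled surfaces of index one in generic metrics. We need a version that is equivariant, ignores the index, and can be iterated. It is proved in sections \ref{sec:base} to \ref{sec:double}.

An extremal configuration of necks may still be mirror symmetric. The main new step, in section \ref{sec:move}, is that a neck cannot rest in the middle of a long conformal cylinder that lies on a loop. Earlier doublings create such cylinders, and these trap the necks of later doublings. In section \ref{sec:period} we use this to give each $G$-orbit of necks of the first doubling a different label. Section \ref{sec:sym} shows that isometries preserve the labels. Finally, section \ref{sec:examples} verifies the hypothesis of Theorem \ref{thm:break} for the Schwarz P surface and for a Schoen H'-T surface. Between them, these two cover all space groups.

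\section{Bases}\label{sec:base}

Fix $\Sigma_0$ and $G$ as in Theorem \ref{thm:break}. Choose a lattice $\Lambda$, normal in $G$, that preserves both sides of $\Sigma_0$. We work in $T=\R^3/\Lambda$ with the finite group $\Gamma=G/\Lambda$. A function $f$ on an invariant surface with unit normal $\nu$ is {\em equivariant} if $f\nu$ is $\Gamma$-invariant. The mean curvature $H$ is normalized so that the first variation of area is $\int Hf\,dA$.

The construction depends on a large integer $N$. The constants $C,c>0$ do not depend on $N$, and $o(1)$ refers to $N\to\infty$. We write $A\lesssim B$ or $A=\tO(B)$ if $|A|\le N^CB$. Put
\[
\eps=e^{-\sqrt N},
\]
so that every positive power of $\eps$ beats the loss allowed in $\lesssim$.

The intermediate surfaces will be minimal only up to finitely many Lagrange multipliers. We absorb these into the metric.

\begin{definition}
Let $N\le K\lesssim1$. A {\em base of complexity $K$} consists of the following $\Gamma$-invariant data: a metric $g$ on $T$ conformal to the flat one, a closed connected embedded two-sided $g$-minimal surface $\Sigma$ with Euler characteristic $\chi<0$, a function $w:\Sigma\to[e^{-K},1]$, and at most $K$ functions $k_\alpha$ on $T$ with $\int_\Sigma k_\alpha\,dA_g=0$, called {\em constraints}. Put
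\[
\hat g=w^{-2}g|_\Sigma,\qquad V=w^2(|A|^2+\operatorname{Ric}(\nu,\nu)),\qquad J=\Delta_{\hat g}+V,\qquad z_\alpha=w^2\partial_\nu k_\alpha .
\]
Distances, integrals and norms on $\Sigma$ refer to $\hat g$, and $\|\cdot\|_j$ is the $C^{j,1/2}$ norm. We require:
\begin{itemize}
\item[(B1)] $\hat g$ has area at most $K$ and injectivity radius at least $c$. Its curvature, $V$ and $d\log w$ are bounded together with their derivatives of each order. The $z_\alpha$ and their derivatives are $\tO(1)$. The curvature of $g$ is $\tO(\eps w^{-2})$ along $\Sigma$.
\item[(B2)] The normal tube of width $e^{-K}$ is embedded. In Fermi coordinates $(x,t)$ on it, $g$, $g^{-1}$, $k_\alpha$ and their derivatives of each order are $O(e^{CK})$.
\item[(B3)] For all equivariant $f$ and all numbers $c_\alpha$,
\[
\|f\|_2+\sum|c_\alpha|\lesssim\Big\|Jf-\sum c_\alpha z_\alpha\Big\|_0+\sum\Big|\int z_\alpha f\Big| .
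\]
\end{itemize}
\end{definition}

The surface $\Sigma_0/\Lambda$ is a base of complexity $N$. We take $g$ flat, $w=1$, and $k_\alpha=t\,h_\alpha(x)$ near the surface, where the $h_\alpha$ are a basis of the equivariant Jacobi fields.

We will use three consequences of the definition. First, by the Gauss equation,
\[
V\ge-\tO(\eps),\qquad \int V=4\pi|\chi|+\tO(\eps),\qquad |\chi|\le CK .
\]

Secondly, we say that the {\em resistance} between two probability measures on $\Sigma$ is at most $\mathcal R$ if the two mean values of every invariant function $f$ differ by at most $(\mathcal R|\Gamma|^{-1}\int|\nabla f|^2)^{1/2}$. Apply the Poincar\'e inequality on dyadic discs and along a chain of at most $CK$ discs of fixed size. This shows that the resistance between two small discs or circles of radius at least $\eps^3$ is at most $CK$, and at most $C\sqrt N$ if their distance is bounded. In the same way, the first nonzero eigenvalue of $-\Delta$ is at least $cK^{-2}$.

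Thirdly, put $\|h\|_*=\sup(1-\Delta)^{-1}|h|$. Subtracting $(\Delta-1)^{-1}$ of the right hand side from $f$, twice, we obtain from (B3)
\begin{equation}\label{eq:star}
\sup|f|+\sum|c_\alpha|\lesssim\Big\|Jf-\sum c_\alpha z_\alpha\Big\|_*+\sum\Big|\int z_\alpha f\Big| .
\end{equation}

\section{The energy of a configuration}\label{sec:energy}

In this section we determine the distance between the two sheets of a doubling, given the positions of the necks. Fix a base and a multiple $m$ of $|\Gamma|$ with $K^{100}\le m\lesssim1$. Put
\[
\lambda=\frac m{2|\chi|}\ge K^{98},\qquad \delta=m^{-4}.
\]
A {\em configuration} is an $m$-tuple $p$ of points of $\Sigma$, made up of free $\Gamma$-orbits, such that
\[
S(p):=\sum_{i\ne j}\beta\big(d(p_i,p_j)/\delta\big)\le1,\qquad \beta(r)=\max(1/r-1,0)^2 .
\]
Its points are at least $\delta/2$ apart.

Let $\eta\ge0$ be a smooth radial function on $\R^2$ with integral $1$, obtained by scaling a fixed function to have support in the disc of radius $\eps$. Let $\ell=\eta*\log|\cdot|$. Using normal coordinates at $y\in\Sigma$, we regard these as functions $\eta_y$, $\ell_y$ near $y$. Put $R_y=2w(y)e^{\ell_y}$, and define $q_y(u)$ and $F_y(u)$ for $u>0$ by
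\[
u=q_y\log(e+R_y/q_y),\qquad F_y(u)=4\pi\int_0^uq_y .
\]
The function $q/u$ is increasing, so $F$ is convex both in $u$ and in $u^2$. By differentiation,
\begin{equation}\label{eq:F}
0\le2\pi qu-F\le\pi q^2,\qquad 2\pi qu-F=-\tfrac12R\,\partial_RF=\pi q^2(1+O(q/R)).
\end{equation}
We abbreviate the subscript $p_i$ to $i$, and define
\[
W(p)=\min_\varphi\int\Big(|\nabla\varphi|^2-V\varphi^2+\tfrac12\varphi^4+\sum\eta_iF_i(|\varphi|)\Big).
\]
Small constants show that $W<0$. The functional is strictly convex in $\varphi^2$, as in \cite{bo}, so there is a unique positive minimizer $\varphi$. It is invariant, and with $q_i=q_i(\varphi)$,
\begin{gather}
J\varphi=\varphi^3+2\pi\sum\eta_iq_i,\label{eq:EL}\\
W=-\tfrac12\int\varphi^4-\sum\int\eta_i(2\pi q_i\varphi-F_i).\label{eq:W}
\end{gather}
The linearized operator $P=-J+3\varphi^2+2\pi\sum\eta_iq_i'(\varphi)$ satisfies $P\varphi>0$. It is thus invertible, and $\varphi$ and $W$ depend smoothly on all data.

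Let $W_0$ be the maximum of $W$ over all configurations. We call $p$ {\em nearly optimal} if $|W(p)|\le2|W_0|$, and {\em good} if $\log|W(p)|\le-2\lambda(1-K^{-20})$.

\begin{proposition}\label{prop:test}
We have $\log|W_0|\le-2\lambda(1-K^{-21})$. In particular, nearly optimal configurations are good.
\end{proposition}

\begin{proof}
Let $h=m^{-1/3}$. The Voronoi cells of a maximal $h$-separated subset of $\Sigma/\Gamma$ have diameter at most $2h$ and area at least $ch^2$. Distribute the $m/|\Gamma|$ orbits among the cells in proportion to $\int\max(V,0)$, up to rounding, keeping all points $\delta$ apart.

Let $f$ be invariant. On each cell, replace $f$ by its mean over a disc of radius $3h$ containing the cell. The squared error is at most $C\sqrt Nh^2\int|\nabla f|^2$, both for the measure $m^{-1}\sum\eta_i$ and for $|V|/|\chi|$. Hence
\[
\Big|\frac1m\sum\int\eta_if^2-\frac1{4\pi|\chi|}\int Vf^2\Big|\le C\Big(N^{1/4}h+\frac1{mh^2}\Big)\|f\|_{H^1}^2\le K^{-32}\|f\|^2_{H^1}.
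\]
The eigenvalue bound gives $\int|\nabla f|^2+K^{-22}\int Vf^2\ge cK^{-23}\|f\|_{H^1}^2$. With $\kappa=2\pi(1+K^{-22})/\lambda$ we conclude that
\[
\int\Big(|\nabla f|^2-Vf^2+\kappa\sum\eta_if^2\Big)\ge0 .
\]
By \eqref{eq:F}, $F_i(u)\ge\kappa u^2$ for $u\ge u_0=\exp(-\lambda(1-2K^{-22}))$. So $W\ge-2\kappa mu_0^2$.
\end{proof}

\begin{proposition}\label{prop:const}
Let $p$ be good, and put $\tau=(|W|/\pi m)^{1/2}$. Then, uniformly,
\[
\log(1/\tau)=(1+o(1))\lambda,\qquad \varphi=(1+o(1))\lambda\tau,\qquad q_i=(1+o(1))\tau .
\]
If a function $\xi$ and its gradient are bounded by $C$, then
\begin{equation}\label{eq:equi}
\frac{2\pi}\lambda\sum\xi(p_i)=\int\xi V+o(1).
\end{equation}
The same holds if the $\eta_i$ carry weights in $[0,1]$ with sum $m$.
\end{proposition}

\begin{proof}
Put $\psi=\log\varphi$ and $\lambda_i=\varphi/q_i=\log(e+R_i/q_i)$. Then
\begin{equation}\label{eq:psi}
\Delta\psi+|\nabla\psi|^2+V-\varphi^2=2\pi\sum\eta_i/\lambda_i .
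\end{equation}
From $\int\varphi^4\le2|W|$ and $\Delta\varphi\ge-C\varphi$ we get $\varphi\le C|W|^{1/4}$, hence $\lambda_i\ge\lambda/4$. Thus $|\Delta\varphi|\le C\eps^{-2}\lambda^{-1}\varphi$, and Harnack's inequality gives $\eps|\nabla\psi|\le C$. Reading \eqref{eq:psi} as a linear equation on discs of radius $2\eps$ improves this to $\eps|\nabla\psi|\le C(\|\nabla\psi\|_{L^2}+1/\lambda)$. By the resistance bound,
\[
\osc\psi\le C\big(K^{1/2}\|\nabla\psi\|_{L^2}+1/\lambda\big).
\]
Integrating \eqref{eq:psi} gives
\begin{equation}\label{eq:int}
\|\nabla\psi\|_{L^2}^2=2\pi\sum\int\eta_i/\lambda_i-4\pi|\chi|+\tO(\eps).
\end{equation}
The right hand side is $O(K)$, so $\osc\psi=O(K)$. As $\lambda_i-\log\lambda_i=-\psi+O(K)$, the $\lambda_i$ agree up to $O(K)$. The left hand side of \eqref{eq:int} is nonnegative, so $\lambda_i\le\lambda+O(K)$. By \eqref{eq:W}, $\log|W|=-2\lambda_i+O(K)$. Since $p$ is good, $\lambda_i=\lambda(1+O(K^{-20}))$.

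Now \eqref{eq:int} gives $\|\nabla\psi\|_{L^2}^2\le CK^{-19}$, so $\osc\psi\le CK^{-9}$. The first claims follow from \eqref{eq:W}. For \eqref{eq:equi}, integrate \eqref{eq:psi} against $\xi$.
\end{proof}

In particular, $e^{CK}\eps^{-C}\tau^{1/5}\lesssim\eps$. We will use this without comment.

\begin{proposition}\label{prop:local}
Let $p$ be good, and put $\sigma_i=\int\eta_iq_i$. Then $|\nabla\varphi|\le C\tau/\eps$, and $q_i=\sigma_i+\tO(\eps\tau)$ on the support of $\eta_i$. With $d=d(\cdot,p_i)$,
\[
\varphi=\sigma_i\log\big(2w(p_i)d/\sigma_i\big)+\tO(\eps\tau)\qquad\text{for }2\eps\le d\le3\eps ,
\]
and this may be differentiated at scale $\eps$. Moreover, $W=-\pi\sum\sigma_i^2+\tO(\eps\tau^2)$.
\end{proposition}

\begin{proof}
Let $Q=\sum\eta_iq_i$. By \eqref{eq:EL}, on every disc of small fixed radius,
\begin{equation}\label{eq:rep}
\varphi(x)=\int\log d(x,y)\,Q(y)\,dy+h(x),\qquad|\nabla h|\le Cm\tau ,
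\end{equation}
where the integral extends over the doubled disc. This gives the gradient bound. For $d\le4\eps$ it also gives
\[
\varphi=\sigma_i\ell_i+\mathrm{const}+O(\osc q_i)+\tO(\eps\tau).
\]
On the support of $\eta_i$, compare this with $\varphi=q_i\log(R_i/q_i)+\tO(\eps\tau)$. Since $\ell_i=\log\eps+O(1)$, the function $q_i\log(2w(p_i)\eps/q_i)$ is constant up to $O(\osc q_i)+\tO(\eps\tau)$. Its derivative in $q_i$ exceeds $\lambda/2$. So $\osc q_i\lesssim\eps\tau$, and the constant is $\sigma_i\log(2w(p_i)/\sigma_i)+\tO(\eps\tau)$. The rest follows from interior estimates and \eqref{eq:W}.
\end{proof}

\begin{proposition}\label{prop:repel}
Put $\gamma=m^{-4}|W_0|$. If $p$ is nearly optimal and $S(p)>0$, there is an equivariant variation of $p$ which decreases $S$ and increases $W+\gamma S$.
\end{proposition}

\begin{proof}
Let $p_1,p_2$ be a closest pair, at distance $d_0<\delta$. Move all points along the gradient of $(d(\cdot,p_1)^2+d_0^2)^{1/2}$, cut off at a fixed radius. This function is convex near $p_1$. So the distances of nearby points satisfy $\dot d_{ij}\ge-Cd_{ij}$, and $\dot d_{12}=1/\sqrt2$. As $|\beta'|$ is largest for the closest pair and $m^2\delta\to0$, we get $-Cm^2/\delta\le\dot S<0$.

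Extend the velocity of $p_i$ to a field $Y$ on the support of $\eta_i$, by radial parallel transport. Differentiating under the minimum and integrating by parts gives $\dot W=4\pi\int Q\,Y\cdot\nabla\varphi+O(m\tau^2)$. Insert \eqref{eq:rep} and symmetrize:
\[
\dot W=2\pi\iint\big(Y(x)\cdot\nabla_x+Y(y)\cdot\nabla_y\big)\log d(x,y)\;Q(x)Q(y)+O(m^2\tau^2),
\]
with the integral taken over nearby pairs. The kernel is at least $-C$, and at least $c/d_0$ for the pair $p_1,p_2$. Thus $\dot W\ge c\tau^2/\delta>\gamma|\dot S|$. Finally, average the variation over $\Gamma$.
\end{proof}

\section{Doubling a base}\label{sec:double}

Let $p$ be a good configuration. Near $p_i$ we use normal coordinates $x$, the distance $d=|x|$, and $r=w(p_i)d$. Let $\zeta=\sigma_i\operatorname{arcosh}(r/\sigma_i)$ where $r\ge\sigma_i$ and $d\le2\eps$. Let $\zeta=\varphi$ at distance more than $3\eps$ from $p$, and interpolate with a cutoff function in between. The surface
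\[
M_p=\{t=\pm\zeta(x)\}
\]
is connected, embedded and invariant. It consists of two {\em sheets} joined by {\em necks} with {\em centers} $p_i$. We orient it by the normal pointing out of the thin region between the sheets. Over $d\le\sqrt\eps$ we use coordinates $(s,\theta)$, where $r=\sigma_i\cosh s$, $\theta$ is the polar angle, and $s$ has the sign of $t$.

Let $D_i$ be a standard smoothing of $\min(d(\cdot,p_i),c)$, and put
\[
w'=w\Big(1+\sum D_i^{-2}\Big)^{-1/2}.
\]
On a neck, $w'=r(1+\tO(\sqrt\eps))$. The metric $w'^{-2}g$ on $M_p$ has bounded geometry and area $O(m^2)$. Norms on $M_p$ refer to it, and $J'$, $z'_\alpha$ are defined using $w'$.

We keep the old constraints and add two new ones for each orbit of necks. They are the invariant extensions of the components of
\begin{equation}\label{eq:k}
k_i=\tau^{-2}\,\xi(t/\tau)\,\xi(r/10\tau)\,w(p_i)\,x .
\end{equation}
Here $\xi$ is even, equal to $1$ on $[0,1/2]$, nonincreasing on $[0,\infty)$, and supported in $(-1,1)$. Up to $\tO(\eps)$, the corresponding $z_i'$ is $-Z(s)(\cos\theta,\sin\theta)$, where $Z\ge0$ is bounded, supported in $|s|\le2$, and at least $c$ near $s=0$.

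\begin{proposition}\label{prop:error}
On $M_p$, the function $w'^2H$, its derivatives, and all the integrals $\int k_\alpha\,dA_g$ are $\tO(\eps\tau)$. Moreover,
\[
\area_g(M_p)=2\area_g(\Sigma)+W(p)+\tO(\eps\tau^2).
\]
\end{proposition}

\begin{proof}
Put $r_0=\tau^{3/4}$. For $r\le r_0$ the surface is a catenoid in the coordinates $(w(p_i)x,t)$, in which $g$ is Euclidean at the origin. By (B2), $w'^2H=\tO(e^{CK}\tau^{3/2})$ there. For $r\ge r_0$ we expand the mean curvature of a graph:
\[
w'^2H=-(w'/w)^2J\zeta+\tO(e^{CK}\tau^{5/4}).
\]
The first term is $\tO(\eps\tau)$. This follows from \eqref{eq:EL} for $d\ge3\eps$, from Proposition \ref{prop:local} for $2\eps\le d\le3\eps$, and from $\Delta_{\R^2}\log|x|=0$ for $d\le2\eps$.

The new constraints integrate to zero over a Euclidean catenoid. For the old ones, the terms linear in $\zeta$ cancel between the sheets. So all these integrals are $\tO(e^{CK}\tau^{3/2})$.

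Up to errors $\tO(\eps\tau^2)$, the part $r\le r_0$ of a neck has area
\[
2\pi r_0^2-\pi\sigma_i^2+2\pi\sigma_i^2\log(2r_0/\sigma_i).
\]
The area of the rest exceeds twice that of its projection by $\int(|\nabla\zeta|^2-V\zeta^2)$. Integration by parts turns this into $-2\pi\sum\sigma_i^2\log(2r_0/\sigma_i)$. Now use Proposition \ref{prop:local}.
\end{proof}

\begin{proposition}\label{prop:linear}
The estimate {\rm(B3)} holds on $M_p$, with the old and new constraints together.
\end{proposition}

\begin{proof}
Let $B$ be the right hand side of (B3) plus $\sqrt\eps\,(\|f\|_2+\sum|c_\alpha|)$. By the Schauder estimates, it suffices to show $\sup|f|+\sum|c_\alpha|\lesssim B$.

We begin with a neck $d\le\sqrt\eps$, which is a cylinder $|s|\le s_i$ with $s_i\lesssim1$. There
\[
(\partial_s^2+\partial_\theta^2+2\operatorname{sech}^2s)f=c_i\cdot z'_i+\tO(B),
\]
and we expand $f$ into Fourier modes in $\theta$. Integrating the first modes against the solution $\operatorname{sech}s$ gives $|c_i|\lesssim B$, because $\operatorname{sech}s_i\lesssim\eps$. By variation of constants, the first modes are multiples of $\operatorname{sech}s$ up to $\tO(B+\|f\|_2e^{|s|-s_i})$. The integral $\int z_i'f$ shows that these multiples are $\tO(B)$. The higher modes are $\tO(B+\|f\|_2e^{|s|-s_i})$, by the maximum principle applied to their $L^2$ norm on circles. The zero mode is found by variation of constants. For $d\le4\eps$ we have $e^{|s|-s_i}\le C\sqrt\eps$, so that
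\begin{equation}\label{eq:neck}
f=a_i\tanh s+b_i(s\tanh s-1)+\tO(B)
\end{equation}
there, with two derivatives and with constants $a_i,b_i=\tO(\|f\|_2)$.

Next we regard the values $f^\pm$ on the sheets as functions on $\Sigma$, in the region $d\ge\eps^3$. Put $f_1=(f^+-f^-)/2$ and $f_2=(f^++f^-)/2$. They satisfy
\[
Jf_1=\sum_{\rm old}c_\alpha z_\alpha+(w/w')^2\tO(B),\qquad Jf_2=(w/w')^2\tO(B).
\]
The restriction of $(w/w')^2$ to this region has $\|\cdot\|_*\lesssim1$.

By \eqref{eq:neck}, $f_1=a_i+\tO(B)$ near $d=\eps^3$. We extend $f_1$ by $a_i$, using a cutoff function. For an old constraint, $\int z'_\alpha f=2\int z_\alpha f_1+\tO(B)$. So \eqref{eq:star} shows that $f_1$, the $a_i$ and the old $c_\alpha$ are $\tO(B)$.

Similarly, $f_2=b_i(\log(2r/\sigma_i)-1)+\tO(B)$ for $\eps^3\le d\le4\eps$. Add $b_i(\ell_i-\log d)$, which vanishes for $d\ge\eps$, and extend the sum by $b_i(\log(R_i/\sigma_i)-1)$. Call the result $u$. Its Laplacian has acquired the terms $2\pi b_i\eta_i$. By Proposition \ref{prop:local},
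\[
1/q_i'(\varphi)=\log(R_i/\sigma_i)-1+\tO(\eps),
\]
so these terms cancel in $Pu$, and $\|Pu\|_*\lesssim B$. Since $P\varphi\ge c\lambda^{-2}\varphi\sum\eta_i$,
\[
\int uPu=\int\varphi^2|\nabla(u/\varphi)|^2+\int\frac{P\varphi}\varphi u^2\gtrsim\int u^2 .
\]
Hence $\int u^2\lesssim B\sup|u|$. Kato's inequality $(1-\Delta)|u|\le C|u|+|Pu|$ gives $\sup|u|\le C\|u\|_{L^2}+\|Pu\|_*$. Together these show that $u$ and the $b_i$ are $\tO(B)$.
\end{proof}

\begin{theorem}\label{thm:double}
For every good configuration $p$ there is a normal graph $M$ over $M_p$, of size $\tO(\eps\tau)$ in every $C^j$ norm, and a combination $\kappa=\sum c_\alpha k_\alpha$ of the old and new constraints, such that
\[
(1+\kappa)g,\qquad M,\qquad w',\qquad k_\alpha/(1+\kappa)
\]
is a base of complexity $m^3$. It depends smoothly on $p$ and on the old base, and
\[
\area_g(M)=2\area_g(\Sigma)+W(p)+\tO(\eps\tau^2).
\]
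\end{theorem}

\begin{proof}
For the graph of an invariant function $f$ we have to solve
\[
w'^2\big((1+\kappa)H+\partial_\nu\kappa\big)=0,\qquad\int k_\alpha\,dA_g=0 .
\]
At $(f,c)=0$ the left hand sides are $\tO(\eps\tau)$. Up to an operator of norm $\tO(\eps)$, their linearization is $(-J'f+\sum c_\alpha z'_\alpha,\int z_\alpha'f)$. This operator has Fredholm index zero, so by Proposition \ref{prop:linear} it has an inverse of norm $\tO(1)$. As $w'\ge c\tau$, the remainder has Lipschitz constant $\tO(\sqrt\eps)$ on the ball of radius $\sqrt\eps\,\tau$. The contraction principle gives a unique solution in this ball, of size $\tO(\eps\tau)$. It is smooth in the parameters by the implicit function theorem.

Elliptic regularity bounds the higher derivatives. The normal tube of $M_p$ of width $c\tau$ is embedded, so $M$ is embedded and (B2) holds. The function $\kappa$ is $\tO(\eps)$, with derivatives at scale $w'$, so (B1) holds. The estimate (B3) persists under a perturbation of size $\tO(\eps)$. The area changes by $\tO(\eps^2\tau^2)$.
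\end{proof}

\section{Moving a neck}\label{sec:move}

Let $p$ be nearly optimal, with minimizer $\varphi$. We want to know what happens to $W$ when the orbit of a point $x$ of $p$ is moved to the orbit of a point $y$. We always choose $y$ at distance at least $\delta$ from $p$ and from its own images. Then the new configuration $p'$ has $S(p')\le S(p)$.

Put $U(y)=\int\eta_yF_y(\varphi)$. On a disc of radius $\eps$, the function $\varphi$ varies by $O(\tau)$ and $\log R_y$ by $O(1)$. By \eqref{eq:F} and the convexity of $F$,
\begin{equation}\label{eq:U}
U(y)-U(x)\ge4\pi q_*\big(\varphi(y)-\varphi(x)\big)-(2\pi+o(1))\tau^2\log\frac{w(y)}{w(x)}-C\tau^2,
\end{equation}
where $q_*=(1+o(1))\tau$ does not depend on $y$.

\begin{proposition}\label{prop:move}
If the resistance between $\eta_x$ and $\eta_y$ is at most $\mathcal R\ge\sqrt N$, then
\[
|\Gamma|^{-1}\big(W(p')-W(p)\big)\ge(1+o(1))\big(U(y)-U(x)\big)-(4\pi^2+o(1))\tau^2\mathcal R .
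\]
\end{proposition}

\begin{proof}
Shift the weight linearly from the orbit of $x$ to that of $y$. The derivative of $W$ along this path is $|\Gamma|(U(y)-U(x))$, evaluated with the current minimizer. As long as the weighted configuration is good, this is $o(\lambda\tau^2)=o(|W|)$ by Proposition \ref{prop:const}. So the configuration stays good, and the minimizer for $p'$ is $\varphi v$ with $v=1+o(1)$.

We have
\[
\int\big(|\nabla(\varphi v)|^2-V\varphi^2v^2\big)-\int\big(|\nabla\varphi|^2-V\varphi^2\big)=\int\varphi^2|\nabla v|^2-\int\varphi J\varphi\,(v^2-1).
\]
Insert \eqref{eq:EL}. By convexity, $F(\varphi v)\ge F(\varphi)+2\pi q\varphi(v^2-1)$, and similarly for the quartic term. The points that do not move therefore contribute nonnegatively, and
\[
\frac{W(p')-W(p)}{|\Gamma|}\ge\frac1{|\Gamma|}\int\varphi^2|\nabla v|^2+U(y)-U(x)+A_y(v_y-1)-A_x(v_x-1).
\]
Here $A_y=2\pi\int\eta_yq_y\varphi$, and $v_y$ is the mean of $v^2$ with weight $\eta_yq_y\varphi$. By \eqref{eq:F}, $A_y-A_x=U(y)-U(x)+o(\tau^2)$. So the terms after the integral add up to
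\[
v_x\big(U(y)-U(x)\big)+A_y(v_y-v_x)+o(\tau^2).
\]
Let $D=|\Gamma|^{-1}\int|\nabla v|^2$. Replacing $\eta_y$ by the new weight changes $\sqrt{\mathcal R}$ only by $O(1)$, so $|v_y-v_x|\le(2+o(1))\sqrt{\mathcal RD}$. Also $A_y=(2\pi+o(1))\lambda\tau^2$. It remains to note that $\lambda^2\tau^2D-4\pi\lambda\tau^2\sqrt{\mathcal RD}\ge-4\pi^2\tau^2\mathcal R$.
\end{proof}

\begin{definition}
A {\em collar of size $L$}, where $N\le L\lesssim1$, is an annulus in $\Sigma$ which is disjoint from its $\Gamma$-images and has conformal coordinates $(s,\theta)\in[-2L,2L]\times\R/2\pi\Z$ such that:
\begin{enumerate}
\item The conformal factor of $\hat g$ lies between $c$ and $N^C$, $V=\tO(\sqrt\eps)$, and $\log w$ is an affine function of $s$ of bounded slope, up to $O(1)$.
\item The resistance between the two boundary circles, computed in the complement of the orbit of the annulus, is at most $CL$.
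\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:barrier}
If a point $x$ of a nearly optimal configuration lies in the part $|s|\le L$ of a collar, its orbit can be moved so that $W$ increases by at least $cL\tau^2$.
\end{theorem}

\begin{proof}
Let $\varphi_\pm$ be the means of $\varphi$ over the circles $s=s(x)\pm L$. We represent $\varphi(x)$ by Green's formula on the cylinder between them. The Dirichlet Green function, with singularity $-\log d$, is positive. It is at least $L/2-C$ on the support of $\eta_x$. The terms $V\varphi$ and $\varphi^3$ in \eqref{eq:EL} contribute $o(\tau)$. Hence
\[
\varphi(x)\le\tfrac12(\varphi_++\varphi_-)-(1-o(1))\tau L/2 .
\]
Only a fraction $O(m\delta)$ of each circle is within $\delta$ of $p$. So there are allowed points $y_\pm$ on the circles with $\varphi(y_\pm)\ge\varphi_\pm-\tau$. Add \eqref{eq:U} for $y_+$ and $y_-$. The terms with $\log w$ cancel up to $o(L\tau^2)$. Thus one of the two points satisfies
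\[
U(y)-U(x)\ge(2\pi-o(1))\tau^2L .
\]
The cylinder between the circles through $x$ and $y$ has resistance $L/2\pi$. It is in parallel with a resistance of at most $CL$. Passing from circles to discs adds $O(N^{1/4})$ to the square root of the resistance. So we may take $\mathcal R=(1-c)L/2\pi$ in Proposition \ref{prop:move}.
\end{proof}

\section{The period problem}\label{sec:period}

We now double four times. Put $M_0=\Sigma_0/\Lambda$ and $K_0=N$. Let $m_j$ be the least multiple of $|\Gamma|$ above $K_{j-1}^{100}$, and let $K_j=m_j^3$. A good configuration $p^j$ of $m_j$ points on $M_{j-1}$ gives a base $M_j$. We write $W_j,\lambda_j,\tau_j,\gamma_j$ for the quantities belonging to {\em level} $j$. Note that $\lambda_1\ge N$ and $\tau_{j+1}\le\tau_j^{100}$.

On a neck of level $j$, the coordinate $|s|$ runs up to $(1+o(1))\lambda_j$. We call the part $|s|\le1$ its {\em core}, the two circles $|s|=\lambda_j/2$ its {\em walls}, and the part between the walls its {\em bead}. By \eqref{eq:equi}, each core of level $j$ contains at least $c\lambda_{j+1}$ points of $p^{j+1}$. For $0<a<1/2$, let $\mathcal A_j(a)$ be the union of the annuli $\big||s|-\lambda_j/2\big|\le a\lambda_j$.

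\begin{proposition}\label{prop:collars}
The components of $\mathcal A_j(1/5)$ are collars of size $\lambda_j/10$ in $M_j$. If $p^{j+1}$ avoids $\mathcal A_j(1/10)$, the two copies in $M_{j+1}$ of each component of $\mathcal A_j(1/15)$ are collars of size $\lambda_j/30$.
\end{proposition}

\begin{proof}
The first condition holds by construction, after changing the coordinates by $o(1)$ to make them conformal. For the second, observe that a function on a sheet extends across the discs $d<\eps/2$ with its Dirichlet integral multiplied by at most $C$. So resistances within a sheet are at most $C$ times those in the surface that was doubled.

The two ends of a component of $\mathcal A_j(1/5)$ are joined through the rest of its neck, one sheet, a neck of another orbit, and the other sheet. This has resistance $O(\lambda_j+K_{j-1})=O(\lambda_j)$. The second claim follows by the observation.
\end{proof}

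Assume that $p^2$ avoids $\mathcal A_1(1/10)$ and that $p^3$ avoids $\mathcal A_2(1/10)$. Cut $M_3$ along the walls of level $3$ and along both copies of the walls of level $2$. Over each bead $b$ of level $2$ there lie two of the resulting pieces. Let $b^+$ be the one nearer to the axis of the neck, and $b^-$ the other. The {\em parity} of $b$ is the parity of the number of points of $p^4$ in $b^+$.

Parities are cheap to change, because $b^+$ and $b^-$ are joined by many necks.

\begin{proposition}\label{prop:flip}
Let $p^4$ be nearly optimal, and let $b$ be a bead of level $2$. One orbit of $p^4$ can be moved so that the parity of the orbit of $b$ changes, no other parity changes, and $W_4$ decreases by at most $C\sqrt N\tau_4^2$.
\end{proposition}

\begin{proof}
Let $Z^\pm\subset b^\pm$ be the copies of the core of $b$, without the discs $d<\eps$ about the points of $p^3$. Each supports a cutoff function $\xi$ with bounded gradient and $\int\xi V\ge c$. By \eqref{eq:equi}, each contains a point of $p^4$. Name these two points $x,x'$ so that $U(x')\ge U(x)$.

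Since $\Delta\varphi\ge-C\varphi$, the mean of $\varphi$ over the disc of radius $1/m_4$ about $x'$ is at least $\varphi(x')-o(\tau_4)$. So this disc contains an allowed point $y$ with $\varphi(y)\ge\varphi(x')-\tau_4$. By \eqref{eq:U}, $U(y)\ge U(x)-C\tau_4^2$. We move $x$ to $y$.

By Proposition \ref{prop:move}, it remains to bound the resistance by $C\sqrt N$. At least $c\lambda_3$ disjoint necks of level $3$ join $Z^+$ to $Z^-$, each of resistance $O(\lambda_3)$. Given an invariant function $f$, one of them therefore has end circles on which the means of $f$ differ by at most $C\|\nabla f\|_{L^2}$. Within each copy, the resistance from such a circle to $\eta_x$ or $\eta_y$ is $O(\sqrt N)$, by the extension argument above.
\end{proof}

Number the orbits of beads of level $1$ by $n=1,\dots,m_1/|\Gamma|$. A bead with number $n$ contains more than $m_1$ points of $p^2$. We {\em mark} the $n$ of these whose orbits come first in the tuple $p^2$. Call $p^4$ {\em admissible} if the beads of level $2$ with odd parity are exactly those with marked centers. A point on a wall may be counted, equivariantly, on either side. This makes admissibility a closed condition.

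Given the earlier levels, let $X_j$ be the compact set of all configurations of level $j$ if $j\le3$, and of the admissible ones if $j=4$. Let $W_j^*$ be the maximum of $W_j$ on $X_j$. The {\em forbidden zone} is empty for $j=1$, and is $\mathcal A_{j-1}(1/10)$ for $j=2,3$. For $j=4$ it consists of $\mathcal A_3(1/10)$ and the copies of $\mathcal A_2(1/30)$.

\begin{proposition}\label{prop:inner}
Every $p\in X_j$ with $W_j(p)\ge W_j^*-\gamma_j/2$ is nearly optimal, avoids the forbidden zone, and has $S(p)\le1/2$.
\end{proposition}

\begin{proof}
Starting from a maximizer of $W_4$ and applying Proposition \ref{prop:flip} at most $m_2$ times, we reach an admissible configuration. This changes $W_4$ by $o(|W_4|)$. So the configurations in question are nearly optimal, at every level.

Suppose that a nearly optimal $p\in X_j$ meets the forbidden zone. By Theorem \ref{thm:barrier} we can increase $W_j$ by $cN\tau_j^2$ without increasing $S$. If $j=4$, this changes the parity of at most one orbit of beads. We restore it at the cost $C\sqrt N\tau_4^2$. The net gain exceeds $\gamma_j$.

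This proves the second claim. It also shows that a maximizer of $W_j+\gamma_jS$ on $X_j$ avoids the walls. By Proposition \ref{prop:repel}, such a maximizer has $S=0$. Hence $W_j+\gamma_jS\le W_j^*$ on $X_j$, which proves the last claim.
\end{proof}

Let $Y$ be the set of all $y=(p^1,\dots,p^4)$ such that, successively for $j=1,\dots,4$,
\begin{equation}\label{eq:Y}
p^j\in X_j,\qquad W_j(p^j)\ge W_j^*-\gamma_j/2 .
\end{equation}
By Proposition \ref{prop:inner}, the marking is locally constant, and the maxima are attained at interior points of $X_j$. Thus $W_j^*$ and $\gamma_j$ depend continuously on the earlier levels. So $Y$ is nonempty and compact, and $M_4(y)$ is a smooth family on a neighborhood of $Y$.

\begin{theorem}\label{thm:period}
If $y$ maximizes the Euclidean area $\Psi(y)$ of $M_4(y)$ on $Y$, then $M_4(y)$ is minimal for the flat metric.
\end{theorem}

\begin{proof}
Multiply each constraint by the conformal factor of the base on which it was introduced, and call the result $k_\alpha^0$. By Theorem \ref{thm:double}, $M_j$ is minimal for a metric $(1+\sum c_\alpha k^0_\alpha)g_{\rm flat}$, and the $k^0_\alpha$ have Euclidean integral zero over $M_j$. In particular, its area in this metric is its Euclidean area. Hence
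\[
\Psi=16\area(M_0)+\sum_{j=1}^42^{4-j}\big(W_j+\tO(\eps\tau_j^2)\big),
\]
where the $j$-th term depends only on $p^1,\dots,p^j$.

If equality held in \eqref{eq:Y} for some $j$, we could replace $p^j$ and the later configurations by maximizers. This would increase $\Psi$, because $\gamma_j$ is much larger than $\eps N^C\tau_j^2$ and $|W_{j+1}|$. Together with Proposition \ref{prop:inner}, this shows that $y$ is an interior point of $Y$. Differentiating $\Psi=\int_{M_4}(1+\sum c_\alpha k_\alpha^0)\,dA$ with the $c_\alpha$ frozen, we find
\begin{equation}\label{eq:crit}
0=d\Psi=\sum c_\alpha\int_{M_4}\partial_yk_\alpha^0\,dA .
\end{equation}

We show that the multipliers of level $j$ vanish, for $j=4,3,2,1$ in turn. Vary $p^j$. The constraints of lower levels do not change, and those of higher levels have multiplier zero. On $M_4$, the function \eqref{eq:k} is supported in $r\le2\tau_j$, on a set of area comparable to $\tau_j^2$. If $p_i$ moves with unit velocity $v$, its derivative there is
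\[
-\tau_j^{-2}\xi(t/\tau_j)\,w(p_i)\,v+O(\tau_j^{-1}\eps^{-2}).
\]
The constraints of the other orbits change only through $\tau_j$, by $O(\tau_j^{-1}\eps^{-2})$. Here we used the crude bound $|d\log|W_j||\le\eps^{-2}$. So the matrix in \eqref{eq:crit} is diagonally dominant, and the multipliers of level $j$ vanish.

Only the constraints $t\,h_\alpha$ of $M_0$ remain. The first variation along a constant invariant vector field $X$ gives $\sum c_\alpha\int_{M_4}X(t\,h_\alpha)\,dA=0$. The integrals converge to $16\int_{M_0}h_\alpha\,X\cdot\nu$. By hypothesis the functions $X\cdot\nu$ span the $h_\alpha$, so these multipliers vanish too.
\end{proof}

\section{The symmetry group}\label{sec:sym}

We lift all surfaces to $\R^3$ and keep their names. The surface $M=M_4$ of Theorem \ref{thm:period} is a connected, embedded, $G$-invariant minimal surface. Its genus per translational unit tends to infinity with $N$. The following completes the proof of Theorem \ref{thm:break}.

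\begin{theorem}
For large $N$, we have $\Sym(M)=G$.
\end{theorem}

\begin{proof}
Let $h\in\Sym(M)$. The Hausdorff distance from $M$ to $M_j$ is at most $\tau_j^{10}$, so $h(M_j)$ is within $2\tau_j^{10}$ of $M_j$. After rescaling by $1/\tau_j$, both surfaces have bounded geometry and embedded tubes of fixed width. They are therefore $C^2$-close at this scale. The curvature of $M_j$ is comparable to $1/\tau_j$ only near the waists of the necks of level $j$, where $M_j$ is close to a catenoid. So $h$ permutes these necks, and it permutes their centers up to errors $o(\tau_j)$.

A bead of level $j$ is, up to a bounded change of $s$, the part of $M_j$ within distance $\tau_je^{\lambda_j/2}$ of its center. The forbidden zones are free of centers. Hence $h$ respects which centers of level $2$ lie in a given bead of level $1$. It also respects which centers of level $4$ lie in $b^+\cup b^-$, for a bead $b$ of level $2$. Finally, $h$ cannot confuse $b^+$ with $b^-$. Indeed, the two are at distance at least $\tau_3$ from each other, and a generic ray from the center of $b$ to its waist meets $b^+$ first.

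So $h$ preserves parities. A bead of level $1$ with number $n$ contains exactly $n$ centers of odd beads. Therefore $h$ maps each neck of level $1$ to a neck in the same $G$-orbit.

Fix a small closed disc in $\Sigma_0$ all of whose points have trivial stabilizer in $\Sym(\Sigma_0)$. By \eqref{eq:equi}, it contains the center of a neck of level $1$. Let $G_1\subset\Sym(M)$ be the stabilizer of this neck. We have shown that $\Sym(M)=G\cdot G_1$. As $N\to\infty$, any sequence of elements of $G_1$ subconverges to a symmetry of $\Sigma_0$ that fixes a point of the disc, hence to the identity. A Lie group has no small subgroups, so $G_1$ is trivial for large $N$.
\end{proof}

\section{The two basic examples}\label{sec:examples}

In this section $\nu$ is the Gauss map. Jacobi fields are the solutions of $\Delta u+2u=0$ in the metric pulled back by $\nu$, and $\mu_1\le\mu_2$ denote the first two eigenvalues of $-\Delta$ in this metric.

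\subsection{The Schwarz P surface}

We place the P surface so that its period lattice is $\Z^3$ and the planes $x_i\in\frac12\Z$ are mirrors. It is invariant under all maps $x\mapsto Ax+b$, where $A$ is a signed permutation matrix and $b$ lies in $\Z^3$ or in $(\frac12,\frac12,\frac12)+\Z^3$. Its quotient by $\Z^3$ has index one and nullity three (\cite{ross,es}).

\begin{proposition}\label{prop:P}
Every $2\Z^3$-periodic Jacobi field on the P surface comes from a translation.
\end{proposition}

\begin{proof}
The mirrors cut the surface into hexagons. The Gauss map sends a hexagon two-to-one onto the octant $x,y,z\ge0$, branched over its center. The edges $1,\dots,6$ go to the arcs $x=0$, $y=0$, $z=0$, twice in this order.

Modulo $2\Z^3$ the six reflections commute. So we have to study the hexagon with Dirichlet conditions on a set $E$ of edges and Neumann conditions on the others. The quoted result gives $\mu_2>2$ for empty $E$, hence for all $E$. If $E$ is a pair of opposite edges, then $\mu_1=2$, with eigenfunction $x$, $y$ or $z$. If $E$ is larger than such a pair, then $\mu_1>2$. Up to symmetry, any other $E$ equals $\{1,3,5\}$ or is contained in $\{1,2,3\}$.

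For $E=\{1,3,5\}$, symmetry reduces the first eigenfunction to the kite $z\ge\max(x,y)$, with Dirichlet condition on $x=0$ only. The function $x$ satisfies the boundary conditions, except that its outward derivative on $z=x$ is positive. Green's formula gives $\mu_1>2$.

For $E=\{1,2,3\}$, symmetry reduces to the octant slit along $x=z\ge y$. The Dirichlet condition holds on $z=0$ and on the part $x\ge z$ of $y=0$. Let $h=y/x$ where $x\ge\max(y,z)$, and $h=1$ elsewhere. For the test function $u=zh$ we compute, in the coordinates $a=y/x$ and $b=z/x$,
\begin{align*}
\int\big(|\nabla u|^2-2u^2\big)&=\int z^2|\nabla h|^2+\oint h^2z\,\partial_nz\\
&=\int_0^1\!\!\int_0^1\frac{b^2(1+a^2)\,da\,db}{(1+a^2+b^2)^{3/2}}+\int_0^1\frac{a^2\,da}{(2+a^2)^{3/2}}-\frac1{2\sqrt3}.
\end{align*}
The two integrands are at most $2b/(3\sqrt3)$ and $a/(3\sqrt3)$, and not identically so. These bounds integrate to $1/(2\sqrt3)$ in total. Hence $\mu_1<2$ for this $E$ and all its subsets.
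\end{proof}

\subsection{The Schoen H'-T surfaces}

By \cite[section 4]{fw}, for every $T>0$ the Weierstrass data
\[
\left(\frac{\vartheta(z-1/6,\,iT)}{\vartheta(z+1/6,\,iT)}\right)^{1/2},\qquad dh=dz
\]
on the rectangle $[0,1/2]\times[0,T/2]$ define a minimal pentagon in a prism over the $(2,3,6)$ triangle. Reflections in the faces extend it to an embedded surface with group $P6/mmm$ and vertical period $1$. Let $\Lambda_0$ be its horizontal lattice. The Gauss map sends the pentagon conformally onto an octant with a slit. The slit starts on the equator and runs along the meridian that divides the right angle at the pole into $\pi/6$ and $\pi/3$.

As $T\to\infty$, the quotient by $\Lambda_0$ degenerates into three singly periodic Scherk surfaces, the {\em towers}. They are joined by six {\em wings} $1\le\operatorname{Im}z\le T-1$, as the vertices and edges of the kagome pattern. The wings form three closed lines, and two lines cross in each tower. On a wing, the derivative of $\nu$ decays exponentially with the distance from the ends.

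\begin{proposition}\label{prop:H}
For large $T$, every Jacobi field with periods $\Lambda_0$ and $6e_3$ comes from a translation.
\end{proposition}

\begin{proof}
Consider such fields $u$ with $\sup|u|=1$, for a sequence $T\to\infty$. By the exponential decay, $u$ is controlled on a wing by its values near the ends. So $u$ subconverges to bounded Jacobi fields on the towers, not all zero.

Modulo six periods, the Gauss map of a tower is a covering of the sphere whose branch values lie on the equator. For such a covering, the only bounded Jacobi fields are linear functions of $\nu$ (\cite[Corollary 15]{mr}). The limits are therefore $a_j\cdot\nu$, $j=1,2,3$, and have period $e_3$. Applying this to $u$ minus its average under vertical translation, we see that $u$ itself has period $e_3$ for large $T$.

Split $u$ according to its parity under the horizontal mirrors. The function $\nu_3$ has one sign between consecutive mirrors, so the odd part is a multiple of $\nu_3$. Now let $u$ be even, so that the $a_j$ are horizontal.

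Let a wing with limit normal $n$ lead from tower $j$ to tower $j'$, and let $\phi$ be the flux of $\nabla u$ through its middle. The mean of $u$ over circles is asymptotically affine, so $(a_{j'}-a_j)\cdot n=T\phi+o(1)$. Green's formula for $u$ and $\nu$ on a tower shows that $\sum\phi\,n$, taken over its four wings, is exponentially small. Opposite wings have opposite normals. So the increments of $a_j\cdot n$ along a line are equal, and they vanish because the line is closed. The limits thus lie in a space of dimension three, with one parameter for each line.

It follows that there are at most three independent even Jacobi fields. Two are translations. A third could be chosen even or odd under each vertical mirror. It would then solve a mixed problem on the slit octant, with Neumann condition on the equator. As its limit is linear in $\nu$, exactly one of the two meridian sides carries the Dirichlet condition.

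Without the slit, this problem has $\mu_1=2$, with a linear eigenfunction. A Dirichlet slit gives $\mu_1>2$. A Neumann slit gives $\mu_1<2$, because the linear function violates the condition on the slit. In that case, cut along the whole meridian. One of the two triangles has Neumann eigenvalues $0,6,\dots$, and the other has first eigenvalue $12$ or $15/4$. Hence $\mu_2>2$, and the third field does not exist.
\end{proof}

\subsection{The space groups}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We use the general positions listed in \cite{ita}, with origin choice 1 and with rhombohedral axes for the $R$ groups.

There are 45 types with a primitive hexagonal lattice. In each, the linear parts belong to $6/mmm$, and modulo the lattice the translation parts are vertical multiples of $1/6$. So each is realized by a subgroup of the symmetry group of the H'-T surface that contains $\Lambda_0$ and $6e_3$.

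In the other 185 types the linear parts are signed permutation matrices. With 14 exceptions, all translation parts lie in $\frac12\Z^3$ or in $(\frac14,\frac14,\frac14)+\frac12\Z^3$. After scaling by $2$, such a group preserves the P surface and contains $2\Z^3$. The exceptions are tetragonal. By \cite{ita1}, they occur as subgroups of cubic groups, containing the conventional cubic lattice, as follows:

\begin{center}
\begin{tabular}{l|l}
Cubic group & Subgroups\\ \hline
$Fd\bar3m$ & $I4_1/amd$, $I4_1md$\\
$Ia\bar3d$ & $I4_1/acd$, $I4_1cd$, $I\bar42d$, $I4_1/a$, $I4_122$, $I4_1$,\\
 & $P4_122$, $P4_322$, $P4_12_12$, $P4_32_12$, $P4_1$, $P4_3$
\end{tabular}
\end{center}

So these, too, preserve the P surface and contain $2\Z^3$. By Propositions \ref{prop:P} and \ref{prop:H}, Theorem \ref{thm:break} applies to all 230 types. Surfaces of different genus are not similar.
\end{proof}

\end{document}
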